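\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{motivatingquestion}{Motivating Question}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem*{nonumberdefinition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bU}{\langle U\rangle}
\DeclareMathOperator{\Hess}{Hess}
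\DeclareMathOperator{\Or}{O}

\title{Positive Flag Curvature on Exotic Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every homotopy sphere of dimension at least five carries a smooth, strongly convex Finsler metric of positive flag curvature. This includes Hitchin's spheres, so there are closed manifolds with positive flag curvature that have no Riemannian metric of positive sectional, or even scalar, curvature. The metrics are not reversible. The construction adapts an idea from Kennard and Wylie's work on positive weighted sectional curvature: a weight that is convex along geodesics can make up for negative curvature. Here the weight is supplied by the Finsler length itself.
\end{abstract}

\maketitle

Flag curvature is the Finsler analogue of sectional curvature, and the two have many of the same topological consequences. The theorems of Bonnet--Myers and Synge hold for Finsler metrics (see \cite{BCS}), as does a version of the sphere theorem \cite{Rademacher}. Since there are far more Finsler metrics than Riemannian ones, a basic problem is to decide whether the extra freedom produces any new positively curved manifolds.

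\begin{motivatingquestion}
Suppose a closed manifold carries a Finsler metric of positive flag curvature. Must it carry a Riemannian metric of positive sectional curvature?
\end{motivatingquestion}

This problem has mostly been approached through homogeneous spaces (see the survey \cite{DengXu}). For invariant metrics in even dimensions, Xu, Deng, Huang, and Hu \cite{XDHH} showed that the Finsler and Riemannian lists agree. For reversible invariant metrics in odd dimensions, Xu and Ziller \cite{XuZiller} showed that they agree apart from five possible candidates. To our knowledge, no closed manifold has been shown to separate the two conditions.

We look instead at exotic spheres. All exotic $7$--spheres have non-negative sectional curvature by Goette, Kerin, and Shankar \cite{GKS}. Recent preprints construct positive sectional curvature on the Gromoll--Meyer sphere \cite{Ouyang,GFL}, on the homotopy spheres of dimensions $7$ through $10$ that have positive scalar curvature \cite{HLY7,GG8,HLY9}, and on certain families in higher dimensions \cite{CDZ,GG}. Our main result is that in the Finsler setting there is no restriction at all (see Theorem \ref{thm:twisted}).

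\begin{main}\label{thm:A}
Every homotopy sphere of dimension $n\geq 5$ admits a Finsler metric of positive flag curvature.
\end{main}

The metrics are $C^\infty$ and strongly convex. As in \cite{BCS}, we do not require $F(-V)=F(V)$, and our construction uses this freedom.

The Riemannian version of Theorem \ref{thm:A} is false. Hitchin \cite{Hitchin} proved that in each dimension $8k+1$ and $8k+2$, $k\geq1$, some homotopy sphere has no metric of positive scalar curvature. The answer to the motivating question is therefore ``no'' in a strong sense.

\begin{main}\label{thm:B}
In each dimension $8k+1$ and $8k+2$, $k\geq 1$, there is a closed, simply connected manifold that admits a Finsler metric of positive flag curvature but no Riemannian metric of positive scalar curvature.
\end{main}

The idea of the proof comes from the weighted sectional curvature
\[\sec(V,W)+\frac{\Hess y\,(V,V)}{y},\qquad y>0,\]
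of Wylie \cite{Wylie} and Kennard--Wylie \cite{KW}. In \cite{KW}, an exponential weight $y$ is used to make this quantity positive on expanding cylinders $\R\times N$ that have negative sectional curvatures. Wylie and Yeroshkin observed that a weight amounts to a reparametrization of geodesics (see \cite{WY,KWY}). We use a class of Finsler metrics whose flag curvature has exactly this form, with $y^{-2}$ equal to the Finsler length per unit length in $N$ (Lemma \ref{lem:weighted}). Where $y$ is sufficiently convex along all geodesics, the metric on $N=\s^{n-1}$ can be moved along an arbitrary path. This gives a neck that realizes any gluing diffeomorphism of two discs.

The scheme of a weighted neck between two discs was used by Li \cite{Li}, building on work of Reiser and Tripaldi \cite{RT}, to put positive Bakry--\'Emery Ricci curvature on all homotopy spheres of dimension at least seven. In our setting the weight cannot be chosen independently of the metric, and all flags have to be controlled. Two tools deal with this. The first is a family of metrics whose weights are convex along every geodesic (Proposition \ref{pro:profile}). It allows us to close one end of the neck. The second is a deformation that magnifies the convexity of the weight by a fixed factor and that can be repeated indefinitely (Lemma \ref{lem:step}). It connects the neck to the other disc.

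\smallskip

Section \ref{sec:def} contains the curvature formulas. Section \ref{sec:ex} introduces the class of examples we work with. The neck is built in Section \ref{sec:neck}, and the two discs are built in Sections \ref{sec:disc1} and \ref{sec:disc2}, where Theorem \ref{thm:A} is proved. Section \ref{sec:future} lists some open questions.

\section{Definitions and curvature formulas}\label{sec:def}

In this section, we compute the curvature of Finsler warped products, and we estimate the effect of slowly changing the metric on the fiber. Throughout the paper, $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Flag curvature}
A Finsler metric is a function $F$ on the tangent bundle that is positively homogeneous of degree one, is smooth and positive away from the zero section, and for which $F^2$ has positive definite Hessian on each fiber. It is determined by its unit cospheres, which are smooth, strongly convex hypersurfaces enclosing the origins of the cotangent spaces.

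Let $t$ be arc length along a geodesic, and denote $d/dt$ by a dot. In a parallel orthonormal frame, the Jacobi fields modulo the tangent direction are the solutions of $\ddot Q+\cR Q=0$. The matrix $\cR$ is symmetric, and the flag curvature is positive if and only if $\cR$ is always positive definite (see \cite{BCS}). If the Jacobi equation has no first order term in some other frame, then the change of frame is constant. Any such frame therefore computes the eigenvalues of $\cR$. See \cite{DV} for a systematic account of this point of view.

\subsection{Warped metrics}
Let $(N,g)$ be a Riemannian manifold of dimension at least two. On the product of an interval with $N$, write covectors as $q\,dr+\xi$, and set $p=|\xi|_g$. We call a Finsler metric \emph{warped} if its cospheres are given by a family, indexed by $r$, of closed convex curves in the $(q,p)$--plane that are symmetric in $p$. Then $p$ is constant along geodesics.

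Each curve has an \emph{outgoing} arc $q=-\ph(r,p)$, where $\dot r>0$, and an \emph{incoming} arc $q=\ph(r,p)$, where $\dot r<0$. The arcs meet at the \emph{turning points}. Each arc has its own function $\ph$, which is even and convex in $p$. If we use $\pm r$ as the parameter, the geodesics are the orbits of the Hamiltonian $\ph(r,|\xi|)$ on $T^*N$, and $dt=\mu\,|dr|$ with $\mu=p\ph_p-\ph$. Set
\[J=(\mu/\ph_{pp})^{1/2},\qquad w=\ph_p/\mu,\qquad Y=w^{-1/2},\]
so that $w$ is the speed of the projection to $N$. With $j=(\log J)_r$ and $k=(\log\mu)_r$, define
\begin{equation}\label{eqn:K}
\cK_1=-\mu^2\ddot J/J=j(k-j)-j_r,\qquad \cK_2=-\mu^2\ddot Y/Y.
\end{equation}

\begin{lemma}\label{lem:warped}
If $g$ has constant curvature $K_N$, then the eigenvalues of $\cR$ are
\[K_1=\mu^{-2}\cK_1\qquad\text{and}\qquad K_2=\mu^{-2}\cK_2+w^2K_N.\]
\end{lemma}

These functions extend continuously to the turning points and to $p=0$. At $p=0$ they agree, by symmetry.

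The next lemma allows $g$ to vary. It will be important that the error in the first diagonal entry can be much smaller than the other errors.

\begin{lemma}\label{lem:slow}
Let $g(\cdot)$ be a smooth path of metrics on a closed manifold $N$ that is constant on $(-\infty,0]$ and on $[1,\infty)$. Let $0<\eta\leq1$, and modify a warped metric by taking $p=|\xi|_{g(\eta r)}$. Consider a point of one of the arcs at which $p>0$ and the following hold:
\begin{itemize}
\item $\ph_p\leq\eta$ and $\nu:=p\ph_{pp}/\ph_p\leq C_0$.
\item The first and second derivatives of $\log\mu$, $\log\ph_p$, and $\log\ph_{pp}$ with respect to $\partial_r$ and $p\partial_p$ are bounded by $C_0$.
\item The same derivatives of $\log(J/p)$ are bounded by $\theta$.
\end{itemize}
Then $\mu^2\cR$ is conjugate to a symmetric block matrix
\[\begin{pmatrix}\cK_1+O(\eta\nu+\eta\theta)&O(\eta\sqrt\nu)\\ O(\eta\sqrt\nu)&\cK_2\,\mathrm{id}+O(\eta)\end{pmatrix},\]
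where the constants depend only on $C_0$ and the path.
\end{lemma}

\begin{proof}[Proof of Lemmas \ref{lem:warped} and \ref{lem:slow}]
We may assume $r$ increases along the geodesic. In this proof, a prime is the total derivative in $r$. Work in a finite atlas of $N$ and put $H=\ph(r,p(r,x,\xi))$. The Jacobi equation is the linear Hamiltonian system given by half the Hessian of $H$ in $(x,\xi)$.

Along the orbit, $x'=O(\eta)$ and $\xi'=O(\eta p)$. Hence we can choose an orthonormal coframe $e^1=\xi/p,e^2,\ldots$ whose first two derivatives are $O(\eta)$. The first two derivatives of $\log p$ are also $O(\eta)$. Introduce canonical variables by $\delta\xi=\sum a_ipe^i$ and $b_i=pe^i(\delta x)$. This adds $\sum a_i(pe^i)'(\delta x)$ to the quadratic Hamiltonian, which becomes
\[\tfrac12\sum m_i^2a_i^2+\sum\beta_{il}\,a_ib_l+\tfrac12H_{xx}(\delta x,\delta x).\]
Here $m_1^2=p^2\ph_{pp}$ and $m_i^2=p\ph_p$ for $i\geq2$, while $\beta_{il}=O(\eta)$ and $H_{xx}=O(p\ph_p)$. For $i=1$ there is a cancellation. Since $\xi\cdot H_\xi=p\ph_p$ and $\xi'=-\ph_p\,p_x$, we have
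\[\sum_l\beta_{1l}b_l=(p\ph_p)_x\,\delta x-\ph_p\,p_x\,\delta x=p\ph_{pp}\,p_x\,\delta x,\]
so $\beta_{1l}=O(\eta\nu)$.

Call a matrix \emph{small} if its $(1,1)$ entry is $O(\eta\nu)$, the rest of its first row and column is $O(\eta\sqrt\nu)$, and its other entries are $O(\eta)$. Note that $m_1/m_i=\sqrt\nu$ for $i\geq 2$. In the variables $P_i=m_ia_i$ and $Z_i=b_i/m_i$, the Hamiltonian is therefore
\[\tfrac12|P|^2+P^TBZ+\tfrac12Z^TVZ,\qquad B=-\mathrm{diag}(m_i'/m_i)+\hat B,\]
where $\hat B$, $\hat B'$, and $V$ are small. Let $S$ and $A$ be the symmetric and skew parts of $B$. Eliminating $P$ gives
\[\left(\tfrac{d}{dr}-A\right)^2Z+\left(V-B^TB-S'-A^2\right)Z=0.\]
A rotation of the frame removes $A$ from the first term. Passing to the parameter $t$ and the unknown $\sqrt\mu\,Z$, we find that $\mu^2\cR$ is conjugate to
\[V-B^TB-S'-A^2+\left(\tfrac14\bar k^2-\tfrac12\bar k'\right)\mathrm{id},\qquad \bar k=(\log\mu)'.\]
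Up to a small matrix, this is diagonal with entries $j_i(\bar k-j_i)-j_i'$, where $j_i=(\log(\sqrt\mu/m_i))'$. Now $\sqrt\mu/m_1=J/p$ and $\sqrt\mu/m_i=Y/\sqrt p$. Replacing total derivatives by partial derivatives changes the first entry by $O(\eta\theta)$ and the others by $O(\eta)$. This proves Lemma \ref{lem:slow}.

If $g$ is fixed, use Fermi coordinates along the projected geodesic and a parallel coframe. Then $p$ is constant, $\hat B=0$, and $V=\ph_p^2K_N\,\mathrm{diag}(0,1,\ldots,1)$. This proves Lemma \ref{lem:warped}.
\end{proof}

\section{Examples with weighted curvature}\label{sec:ex}

In this section, we describe the metrics that make up most of the construction. Unless stated otherwise, $N$ is the unit sphere $\s^{n-1}$ with $n\geq3$.

\subsection{Mechanical metrics}
The following is a case of Darboux's description \cite{Darboux} of the Lagrangians with prescribed extremals. The extremals here are the motions of a particle on a line.

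Fix a positive function $f$ on $\R$ that is integrable at $-\infty$. We call it the \emph{profile}. For real $U$ and $v$, set $E=U-v^2/2$ and
\begin{gather*}
P(E)=\int_{-\infty}^Ef,\qquad M(U)=\int_\R f(U-\zeta^2/2)\,d\zeta,\\
L_0(U,v)=\int_{-v}^\infty(v+\zeta)f(U-\zeta^2/2)\,d\zeta=\int_0^\infty\zeta\, f(E+\zeta v-\zeta^2/2)\,d\zeta.
\end{gather*}

\begin{nonumberdefinition}
Given functions $U(r)$ and $h(r)$ with $0<h<M(U)$, the associated \emph{mechanical metric} is
\[F=|\dot x|\,L,\qquad L=L_0(U,v)-hv,\qquad v=\dot r/|\dot x|,\]
where $\dot x$ is the component tangent to $N$.
\end{nonumberdefinition}

Set $h^-=h$ and $h^+=M-h$. With $\pm$ the sign of $v$, we have
\begin{equation}\label{eqn:split}
L=h^\pm|v|+L_-,\quad L_-=\int_{-\infty}^E(1-z)f(e)\,de,\quad z=\frac{|v|}{\sqrt{v^2+2(E-e)}}.
\end{equation}
Thus $L>0$ and $L_{vv}=f(E)>0$. If $f$ is a multiple of $(a-E)^{-3/2}$ near $-\infty$, then
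\begin{equation}\label{eqn:radial}
F=h^\pm|\dot r|+\frac{c\,|\dot x|^2}{|\dot r|+\sqrt{\dot r^2+2(a-U)|\dot x|^2}}
\end{equation}
near $\dot x=0$. In this case $F$ is a smooth Finsler metric.

From now on, a prime on a function of $(U,v)$ denotes the derivative in $v$ \emph{with $E$ held fixed}. Define
\[\cS(L)=\frac{3L'^2}{2L}-L''\qquad\text{and}\qquad\cN(L)=2L+vL'.\]

\begin{lemma}\label{lem:weighted}
Let $s$ be arc length along the projection of a geodesic to $N$, and let $y=L^{-1/2}$. Then
\[K_1=y^4\left(-U_{rr}+\frac{y_{ss}}y\right),\qquad K_2=y^4\left(K_N+\frac{y_{ss}}y\right).\]
In particular, the flag curvature is positive if $K_1>0$ and $U_{rr}\geq-K_N$. Moreover,
\begin{equation}\label{eqn:K1}
2L^3K_1=\frac{3L_s^2}{2L}-L_{ss}-2U_{rr}L,
\end{equation}
and this equals $U_r^2\,\cS(L)-U_{rr}\,\cN(L)$ if $h$ is a function of $U$.
\end{lemma}

\begin{proof}
The momenta are $q=L_v$ and $p=L-vL_v=P(E)$. Hence $E$ is constant along geodesics, $r_s=v$, and $v_s=U_r$. On either arc,
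\begin{equation}\label{eqn:data}
\ph_p=\frac1{|v|},\quad\ph_{pp}=\frac1{f(E)|v|^3},\quad\mu=\frac L{|v|},\quad J^2=f(E)v^2L,\quad Y=\frac1y.
\end{equation}
Since $d/dt=y^2\,d/ds$, the second $t$--derivative of any quotient $b/y$ is $y^2(yb_{ss}-by_{ss})$. Apply this to $b=v$ and $b=1$, and use Lemma \ref{lem:warped}. The remaining statements follow from the chain rule.
\end{proof}

We record two computations. For $v<0$,
\begin{equation}\label{eqn:moments}
|v|L_-'=\int_{-\infty}^E z(1-z^2)f,\qquad v^2L_-''=3\int_{-\infty}^E z^3(1-z^2)f.
\end{equation}
As $L_-$ is even in $v$, it follows that $\cN(L_-)=\int_{-\infty}^E(1-z)^2(2+z)f\geq0$ for all $v$. Second, for a positive function $b(U)$,
\begin{equation}\label{eqn:linear}
\cS(b|v|)=|v|^3\left(\frac{3b_U^2}{2b}-b_{UU}\right)+\frac{3b}{2|v|},\qquad\cN(b|v|)=|v|^3b_U+3|v|b.
\end{equation}

\subsection{Choice of the profile}
The inequality $\cS(L_0)\geq0$ says that $L_0^{-1/2}$ is a convex function of $v$ for each $E$. We need it for a profile that decays more slowly than $|E|^{-3}$ at $-\infty$. The proof is given in the next subsection.

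\begin{proposition}\label{pro:profile}
There is a smooth profile $f_1$ with positive derivative that equals $E^2$ near $+\infty$, equals $c_1(a_1-E)^{-11/4}$ near $-\infty$, and satisfies $\cS(L_0)\geq0$ for all $(U,v)$.
\end{proposition}

For small $\kappa>0$, the profile $f_\kappa(E)=\kappa^2f_1(E/\kappa)$ has the same properties, with constants $c_\kappa=c_1\kappa^{19/4}$ and $a_\kappa=a_1\kappa$. To obtain smooth metrics, we change it very far out. Fix a smooth function $\hat f$ on $(-\infty,0)$ with positive derivative that equals $|E|^{-11/4}$ on $[-1,0)$ and a positive multiple of $|E|^{-3/2}$ on $(-\infty,-2]$. For $R\geq1$, set
\[f_{\kappa,R}(E)=c_\kappa R^{-11/4}\hat f\left((E-a_\kappa)/R\right)\quad\text{for }E\leq a_\kappa-R/2,\]
and $f_{\kappa,R}=f_\kappa$ elsewhere. Our metrics will have the profile $f=f_{\kappa,R}$, where $\kappa$ is small and $R$ is chosen last.

Since $f$ is made of rescaled copies of two fixed functions, the following hold with constants independent of $\kappa$ and $R$. The derivatives of $\log f$ and $\log(P/f)$ with respect to $p\partial_p=(P/f)\partial_E$ are bounded, and
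\begin{equation}\label{eqn:fbounds}
P/f\leq C(\kappa+|E|),\qquad f(E)\leq C(1+|E|)^{-3/2}\ \text{ for }E\leq1.
\end{equation}
Let $f_0=E_+^2$, where $E_+=\max(E,0)$. Then $f-f_0$ is supported in $E\leq C\kappa$, and
\begin{equation}\label{eqn:small}
\int|f-f_0|=o(1),\qquad\int|f-f_0|(e)\min\left(1,\frac{e^2}{U^2}\right)de=o(1)\,U^{-7/4}
\end{equation}
as $\kappa\to0$, uniformly for $1\leq U\leq2R$.

We refer to the data defined by $f_0$ as the \emph{model}. In the model, $M=cU^{5/2}$, $p=E^3/3$ for $E>0$, and $L=h^\pm|v|$ for $E\leq0$. The model is a Finsler metric only on the cone $E>0$, but \eqref{eqn:K1} defines $K_1$ for all $E$.

\begin{remark}\label{rem:limit}
Fix a compact interval of positive values of $U$, and let $\kappa\to0$. The following hold uniformly in $R$. The function $M$ converges smoothly to that of the model, and so does $L$ on the set $E\geq E_0$, for any $E_0>0$. On the set $E\leq E_0$, with $E_0$ small, the term $L_-$ and its first two $U$--derivatives at fixed $E$ are $O(p)$ by \eqref{eqn:split}. Here $p\leq E_0^3/3+o(1)$, so this term is negligible compared to $h^\pm|v|$. In particular, a strict lower bound $L^3K_1\geq c(1+|v|^3)$ for the model implies $K_1>0$ in all directions once $\kappa$ is small.
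\end{remark}

\subsection{Proof of Proposition \ref{pro:profile}}
For $\vt\in[-\frac12,\frac4{11}]$, let $f^\vt(E)=(1-\vt E)_+^{-1/\vt}$, with $f^0=e^E$. If $\vt>0$, we only use it for $E<1/\vt$. We prove the inequality for these profiles and then let $\vt$ vary slowly. In this subsection, $L=L_0$.

\smallskip
\emph{Step 1: Suppose $v<0$ and $f(E)>0$. If $f^{-2/5}$ is strictly convex on the interval where $f>0$, then $\cS(L)>0$.}

We use the sign change argument of Karlin and Novikoff \cite{KN}. For $T>E$, the profile $\bar f(e)=c\,(T-e)^{-5/2}$ has
\[\bar L=\bar c\,\bigl(\sqrt{2(T-E)}-v\bigr)^{-2},\]
where $\bar c$ is independent of $v$. Hence $\cS(\bar L)=0$. (This is a limiting form of Berwald's flat metric \cite{Berwald}.) By \eqref{eqn:moments}, $0<|v|L'/L<2$, so we can choose $T$ and $c$ such that $\bar L=L$ and $\bar L'=L'$ at the given point. The signed measure $(1-z)(f-\bar f)\,de$ on $(-\infty,E)$ then annihilates $1$ and $z(1+z)$. Since $\bar f^{-2/5}$ is linear, this measure is non-zero, is non-negative on some interval, and is negative off that interval.

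Now $z$ is monotone in $e$, and $z^3(1+z)$ is a strictly convex function of $z(1+z)$. Subtracting its chord over the interval shows that it has negative integral. By \eqref{eqn:moments}, this means $L''<\bar L''$, so $\cS(L)>0$.

\smallskip
\emph{Step 2: For $f=f^\vt$, $U=0$, and $v\geq0$, we have $\cS(L)\geq c(1+v)^3$.}

Here $M$ is a multiple of $(1-\vt U)^{1/2-1/\vt}$, so at $U=0$
\[\frac{3M_U^2}{2M}-M_{UU}=\tfrac12\left(1-\tfrac\vt2\right)\left(1-\tfrac{5\vt}2\right)M>0.\]
By \eqref{eqn:split} and \eqref{eqn:linear}, this proves the claim for large $v$, and also where $f(E)=0$. It remains to show $\cS(L)>0$ where $f(E)>0$. By the homogeneity of $f^\vt$, we may normalize $E=0$ in place of $U=0$. Then $d=1-\vt v^2/2>0$, and
\[d\,L''=\left(1+\tfrac\vt2\right)vL'+2(1-\vt)L.\]
To see this, integrate the $\zeta$--derivative of $(1-\vt)\zeta^2f+\frac\vt2\zeta^3(v-\zeta)f'$ over $(0,\infty)$, where $f$ is evaluated at $e=\zeta v-\zeta^2/2$, and use $(1-\vt e)f''=(1+\vt)f'$.

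With $\la=L'/L>0$, we obtain
\[d\,\cS(L)/L=\tfrac32d\la^2-\left(1+\tfrac\vt2\right)v\la-2(1-\vt).\]
At a zero of this function, $\la'=\la^2/2$, and the derivative of the right side is
\[\la\left(1-\tfrac{5\vt}2\right)\left(1+\tfrac{v\la}2\right).\]
This is positive for $v\geq0$. The function is positive for $v<0$ by Step 1, so it has no first zero.

\smallskip
\emph{Step 3: Slow variation.}

Fix a smooth function $\Theta:\R\to[-\frac12,\frac4{11}]$ equal to $\frac4{11}$ near $-\infty$ and to $-\frac12$ near $+\infty$. For $\ep>0$, define $f$ and $\ell>0$ by
\[f'=f/\ell,\qquad\ell'=-\Theta(\ep\log f).\]
Using $\log f$ as the independent variable, one sees that $f$ is defined on all of $\R$. After a translation and multiplication by a constant, it has the required form at both ends. Since $(f^{-b})''=b(b+\ell')f^{-b}\ell^{-2}$, the function $f^{-2/5}$ is strictly convex and $f^{-4/11}$ is convex. Step 1 covers $v<0$.

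Suppose the inequality fails at points $(U,v)$ with $v\geq0$ for a sequence $\ep\to0$. Translate and rescale so that $U=0$ and $f(0)=\ell(0)=1$, and assume $-\ell'(0)\to\vt$. Convexity of $f^{-4/11}$ gives $f\leq C(1+|E|)^{-11/4}$ for $E\leq0$. The functions $f'$ and $f/\ell^2$ are non-decreasing, and $f''$ is comparable to $f/\ell^2$. Hence $f^{(i)}(E)\leq Cf^{(i-1)}(E+\delta)/\delta$ for $i=1,2$ and all $\delta>0$, and so
\[0\leq f^{(i)}(E)\leq C(1+|E|)^{-11/4-i}\qquad(E\leq0,\ i\leq2).\]
The functions $f^{(i)}$ converge to $(f^\vt)^{(i)}$ where $1-\vt E>0$, by the differential equation. Where $1-\vt E<0$ and $E<0$, they converge to zero by the monotonicity of $f$ and the inequality involving $\delta$. Since
\[L^{(i)}=\int_{-v}^\infty(v+\zeta)^{i+1}f^{(i)}(-\zeta^2/2)\,d\zeta,\]
dominated convergence shows that $L^{(i)}/(1+v)^{i+1}$ converges uniformly for $v\geq0$. The limit for $i=0$ is bounded away from zero, so $\cS(L)/(1+v)^3$ converges uniformly as well. This contradicts Step 2.\qed

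\section{Changing the metric on the fiber}\label{sec:neck}

Throughout this section, $h=U^{-9/4}$ and $U_r=\sigma(U)>0$. We use $U$ as the coordinate on the base, so a mechanical metric is determined by its \emph{slope} $\sigma$.

\begin{proposition}[The neck]\label{pro:neck}
For all sufficiently large $U_0$, the following holds. Let $A>0$, and let $g(0)$ and $g(1)$ be metrics of constant curvature one on $\s^{n-1}$. There is $A'>0$ such that, for all small $\kappa$ and all large $R$, the cylinder $[U_0,2R]\times\s^{n-1}$ has a Finsler metric of positive flag curvature that is
\begin{itemize}
\item mechanical with fiber $g(0)$ and slope $A\,U^{1/2}$ on $[U_0,2U_0]$, and
\item mechanical with fiber $g(1)$ and slope $A'\,U^{3/8}$ on $[R/2,2R]$.
\end{itemize}
\end{proposition}

The proof has three parts. We first make $\sigma/\sqrt U$ large, then change the fiber metric, and finally continue out to $U=2R$. The first two parts take place on an interval that is independent of $\kappa$ and $R$.

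\subsection{Curvature of the model}
We compute $\ph$, $\mu$, and $\cK_i$ in the coordinate $\tau=\log U$. This multiplies the first three quantities in \eqref{eqn:data} by $U/\sigma$. Set $\alpha=(\log\sigma)_\tau$ and $u=E/U\leq1$. Lemma \ref{lem:weighted} gives
\begin{equation}\label{eqn:neckK}
\cK_1=\frac{U^2}{2v^2L}\left(\cS(L)-\frac\alpha U\cN(L)\right),\qquad\cK_2=\cK_1+\frac{\alpha U}{v^2}.
\end{equation}
On the incoming arc of the model, for $E>0$, expanding \eqref{eqn:split} gives
\begin{equation}\label{eqn:v2L}
v^2L=\tfrac1{12}E^4B(u)+U^{-3/4}(2-2u)^{3/2},\qquad B(u)=1-\tfrac3{10}u+O(u^2),
\end{equation}
where $B$ is smooth and positive on $[0,1)$. We measure the share of the second term by
\[\omega=\frac{2^{3/2}U^{-3/4}}{\frac1{12}E^4+2^{3/2}U^{-3/4}}.\]

\begin{lemma}\label{lem:model}
There are $u_0\in(0,\frac12)$ and $c>0$ such that the model satisfies the following for all large $U$ and all $\alpha\in[\frac38,\frac12]$.
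\begin{enumerate}
\item If $u\geq u_0$, then $\cS(L)-\frac\alpha U\cN(L)\geq cU^2$.
\item If $u\leq0$, or if $v>0$ and $u\leq u_0$, then $\cK_1\geq c$.
\item If $v<0$ and $0<u\leq u_0$, then $\cK_1\geq c\left(u^2+(\frac12-\alpha)u+\omega\right)$.
\end{enumerate}
Parts (1) and (2) also hold for $\alpha$ slightly larger than $\frac12$.
\end{lemma}

\begin{proof}
If $L$ is a multiple of $U^m|v|$, then \eqref{eqn:linear} gives
\[\cK_1=\frac m2\left(\frac m2+1-\alpha\right)+\frac{3U^2}{4v^4}-\frac{3\alpha U}{2v^2}.\]
For $v^2\geq2U$, the last term is at least $-3\alpha/4$. The sum is then bounded below by a positive constant for $m=-9/4$ and for $m=5/2$. On the outgoing arc, $L=Mv\,(1+O(u_+^4+U^{-19/4}))$, with the same error for the $\tau$--derivatives. This proves (2).

Next, drop the term $hv$ from $L$, and take $E>0$ and $U=r^2/2$, so that $\alpha=\frac12$. Along a geodesic, $v=\sqrt{2E}\sinh s$. With $Z=e^{2s}$, we have $u=4Z/(1+Z)^2$, and integration gives $L=cE^3Z(5+4Z+Z^2)$. Hence
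\begin{equation}\label{eqn:explicit}
\frac{y_{ss}}y-U_{rr}=\frac{Z^2(28+32Z+8Z^2)}{(5+4Z+Z^2)^2}>0.
\end{equation}
Lowering $\alpha$ increases $\cK_1$, because $\cN>0$. On the set $u\geq u_0$, the term $hv$ is negligible as $U\to\infty$, so (1) follows by scaling.

For (3), note that $u_\tau=-u$ and $\omega_\tau=-\frac34\omega(1-\omega)$, and that
\begin{equation}\label{eqn:l}
k=2j+l,\qquad l=(\log\ph_{pp})_\tau=1-\alpha-\frac3{2(1-u)}.
\end{equation}
By \eqref{eqn:v2L}, both $j$ and $\cK_1$ are smooth functions of $(u,\omega)\in[0,1)\times[0,1]$ that vanish at $(0,0)$. At $u=0$ we have $j=-\frac38\omega$, so
\[\cK_1(0,\omega)=\tfrac9{64}\omega^2+\tfrac38\left(\tfrac12+\alpha\right)\omega-\tfrac9{32}\omega(1-\omega)\geq\tfrac38\left(\alpha-\tfrac14\right)\omega.\]
At $\omega=0$ we have $j=\frac3{20}u+O(u^2)$, and \eqref{eqn:explicit} gives $\cK_1(u,0)\geq cu^2+(\frac12-\alpha)j$. Finally, $\cK_1(u,\omega)=\cK_1(u,0)+\cK_1(0,\omega)+O(u\omega)$, which proves (3) for small $u_0$.
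\end{proof}

\subsection{Increasing the slope}
To increase $\sigma/\sqrt U$, we need $\alpha>\frac12$ somewhere. For a mechanical metric this produces negative curvature, through the term of $\cK_1$ that is linear in $u$. We cancel that term by leaving the mechanical class.

\begin{lemma}\label{lem:step}
There is $\ep>0$ with the following property. Starting at any large value of $U$, the slope of the model can be changed from $A\sqrt U$ to $A\sqrt U/(1-\ep)$ over a compact interval so that, after a modification of the incoming arc with compact support in $\{0<u<u_0\}$, the estimates of Lemma \ref{lem:model} for $\alpha=\frac12$ hold with a smaller $c$, and $\cK_2>0$.
\end{lemma}

In part (1) of Lemma \ref{lem:model}, the left side is of course evaluated with the new slope.

\begin{proof}
Let $\tau_0$ be the starting point. Let $\Gamma$ be a translate of a fixed smooth function such that $\Gamma=0$ for $\tau\leq\tau_0$, $\Gamma=1$ for $\tau\geq\tau_0+1$, and $\int e^{-\tau}\Gamma\,d\tau=0$. Set
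\[X=1-\ep\Gamma,\qquad\sigma=\frac{A\sqrt U}X,\qquad\delta(\tau)=-\frac{3\ep}{20}\int_\tau^\infty e^{\tau-\zeta}\,\Gamma(\zeta)\,d\zeta.\]
Then $\delta=0$ for $\tau\leq\tau_0$, $\delta$ is constant for $\tau\geq\tau_0+1$, and
\begin{equation}\label{eqn:delta}
\tfrac3{20}+\delta-\delta_\tau=\tfrac3{20}X.
\end{equation}
Since $\alpha=\frac12+O(\ep)$, parts (1) and (2) of Lemma \ref{lem:model} persist. On the incoming arc,
\[\frac\sigma U\,\ph=-h+(2U)^{-1/2}p+2^{-7/2}U^{-3/2}E^4\,(1+O(u)),\qquad p=E^3/3.\]
Add $2^{-3/2}\delta\chi\,U^{-5/2}E^5$ to the right side, where
\[\chi=\chi_0(4u/u_0)\,\chi_0(E/E_1)\,\chi_0(U/U_2)\,\bigl(1-\chi_0(E/E_2)\bigr)\]
and $\chi_0$ is a fixed cutoff function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We take $E_1=e^{\tau_0+1}$. We then choose $U_2\geq E_1$ so large that $u\leq\omega$ whenever $E\leq2E_1$ and $U\geq U_2$. Finally we choose $E_2>0$ so small that $u\leq\omega$ whenever $E\leq2E_2$ and $e^{\tau_0}\leq U\leq2U_2$.

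The derivatives of $\chi$ with respect to $\partial_\tau$ and $p\partial_p$ are bounded independently of these choices. So the added term changes $\log\mu$, $\log\ph_p$, $\log\ph_{pp}$, and their derivatives by $O(\ep u)$. In particular, the arc stays strongly convex. Together with the change of slope, it changes $\cK_2$ by $O(\ep)$ and $\cK_1$ by $O(\ep u+\ep\omega)$. By \eqref{eqn:neckK}, $\cK_2$ stays positive.

It remains to show that the change in $\cK_1$ is $O(\ep u^2+\ep\omega)$. This is clear where $u\geq u_0/4$ or $u\leq\omega$. Elsewhere $\chi=\chi_0(E/E_1)$. Since $p\partial_p=\frac13E\partial_E$, the added term multiplies $\mu$ and $\ph_{pp}$ by $1+8\delta u$ and $1+10\delta u$, to leading order, where $\chi=1$. For $\tau\leq\tau_0+1$ we therefore have, modulo $u^2$ and $\omega$,
\[\log(J/p)\equiv\mathrm{const}-\left(\tfrac3{20}+\delta\right)u.\]
By \eqref{eqn:delta}, $j\equiv\frac3{20}Xu$. Since $k=-1+X_\tau/X+O(u+\omega)$, we get $\cK_1\equiv jk-j_\tau\equiv0$. For $\tau\geq\tau_0+1$, the function $X$ is constant and $j\equiv b(p)u$ for some function $b$, so again $\cK_1\equiv0$. Thus the change in $\cK_1$, which is $O(\ep)$ as a smooth function of $(u,\omega)$, has no constant term and no term linear in $u$. This proves the lemma.
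\end{proof}

\subsection{Proof of Proposition \ref{pro:neck}}
Join $g(0)$ to $g(1)$ by a path of convex combinations that is constant outside $[0,1]$.

\smallskip
\emph{Changing the fiber metric.} We claim there is $\eta>0$, depending only on the path, with the following property. Consider a $\tau$--interval $[\tau_1,\tau_1+1/\eta]$ on which
\begin{equation}\label{eqn:ready}
\alpha=\tfrac38,\qquad U\geq1/\eta,\qquad\sigma/\sqrt U\geq1/\eta,
\end{equation}
and use the fiber metric $g(\eta(\tau-\tau_1))$. Then the flag curvature is positive over this interval for all small $\kappa$ and all $R$.

We first treat the model on the cone $E>0$. For $u\geq u_0$, rescale $N$ near a given point by $\sigma/\sqrt U$, and multiply $F$ by a suitable constant. As $\eta\to0$, the result converges smoothly to the model with $h=0$, $\alpha=\frac38$, and flat fiber. This has positive curvature by \eqref{eqn:explicit} and Lemma \ref{lem:weighted}.

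For $0<u\leq u_0$, we apply Lemma \ref{lem:slow}. We have $\ph_p=U/(\sigma|v|)\leq\eta$ and $\nu=E/(3v^2)\leq u$, and the other bounds hold with a universal $C_0$. On the outgoing arc, $\cK_1$ and $\cK_2$ are at least $c$, so the curvature is positive for small $\eta$. On the incoming arc, $\cK_1\geq c(u+\omega)$ and $\cK_2\geq c$. Since $p\partial_pu=u/3$ and $p\partial_p\omega=-\frac43\omega(1-\omega)$, Equation \eqref{eqn:v2L} lets us take $\theta=C(u+\omega)$. The matrix in Lemma \ref{lem:slow} is then positive definite for small $\eta$.

Now take the profile $f_{\kappa,R}$, and consider the set $E\leq E_0$. By \eqref{eqn:data}, \eqref{eqn:fbounds}, and the sentence preceding \eqref{eqn:fbounds}, the hypotheses of Lemma \ref{lem:slow} on $\ph_p$, $\ph_{pp}$, and $\nu=P/(fv^2)$ hold with a universal $C_0$. We also have $p\partial_p\mu=\nu p\ph_p$. By Remark \ref{rem:limit}, if $E_0$ and $\kappa$ are small in terms of the interval and $\sigma$, then $\log\mu$ is as close as we like to $\log(Uh^\pm/\sigma)$, together with the relevant derivatives. Lemma \ref{lem:model}(2) then gives $\cK_2\geq\cK_1\geq c/2$. So Lemma \ref{lem:slow} gives $\mu^2\cR\geq c/4$ for $p>0$, and by continuity for $p=0$. On the compact set $E\geq E_0$, positivity passes from the model to small $\kappa$. This proves the claim.

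\smallskip
\emph{Choosing the slope.} Start with $\sigma=A\sqrt U$ on $[U_0,2U_0]$. Apply Lemma \ref{lem:step} repeatedly, and then lower $\alpha$ from $\frac12$ to $\frac38$ over a unit $\tau$--interval. With enough repetitions, \eqref{eqn:ready} holds on the next interval of length $1/\eta$. Change the fiber metric there, and keep $\alpha=\frac38$ from then on. The modifications from Lemma \ref{lem:step} are fixed functions of $(\tau,p)$ with compact support away from $p=0$, and we add the same functions to $\ph$ when $\kappa>0$. By Remark \ref{rem:limit} and the claim, the curvature is positive on any fixed compact interval if $\kappa$ is small.

\smallskip
\emph{The rest of the cylinder.} It remains to show that $K_1>0$ for $\alpha=\frac38$ and $U_0\leq U\leq2R$, when $\kappa$ is small independently of $R$. Fix a small $u_1\in(0,u_0)$. Suppose that $v>0$ or $|u|\geq u_1$. By \eqref{eqn:split} and \eqref{eqn:small}, $L$ differs from the model by a factor $1+o(1)$, uniformly, and the same holds for two derivatives in the natural scale. (For $v<0$ and $u\leq-u_1$, this uses $L_-=o(U^{-7/4})$ and $h|v|\geq U^{-7/4}$.) Lemma \ref{lem:model} covers these directions.

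For $v<0$ and $|u|\leq u_1$, set $W=v^2L$. By \eqref{eqn:K} and \eqref{eqn:l},
\[2W\cK_1=\frac{3W_\tau^2}{2W}+lW_\tau-W_{\tau\tau}\geq lW_\tau-W_{\tau\tau},\qquad l=-\tfrac78+O(u).\]
The right side is linear in $W$. For the model, $W$ is given by \eqref{eqn:v2L} with $E_+$ in place of $E$, and the right side is at least $c\,(U^{-3/4}+E_+^5/U)$ if $u_1$ is small. The first two $\tau$--derivatives of the kernel $v^2(1-z)$ are bounded by $C\min(U,(E-e)^2/U)$. By \eqref{eqn:small}, the contribution of $f-f_0$ is therefore $o(1)(U^{-3/4}+E_+^2/U)$. Since $E_+^2\leq1+E_+^5$, the sum is positive.\qed

\section{Cheeger deformations and the first disc}\label{sec:disc1}

In this section, we close the small end of the neck. Fix a large $U_0$ as in Proposition \ref{pro:neck}. The point of the next result is that $A$ does not depend on $\kappa$ or $R$.

\begin{proposition}\label{pro:disc1}
There is $A>0$ such that, for all small $\kappa$ and all $R$, the disc $D^n$ has an $\Or(n)$--invariant Finsler metric of positive flag curvature with the following property. Near the boundary, which lies at $U=2U_0$, it is mechanical with $h=U^{-9/4}$ and slope $A\sqrt U$, and $U$ increases toward the boundary.
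\end{proposition}

We first make the metric reversible. We then shrink the fibers by the operation on cometrics that underlies Cheeger deformations \cite{Cheeger}.

\begin{proof}
\emph{Step 1: Reaching a reversible metric.}
In the model, choose a small $U_1>0$ and a function $h$ on $[U_1,U_0]$ with $0<h_U<M_U$, with $h=M/2$ on $[U_1,2U_1]$, and with $h(U_0)=U_0^{-9/4}$. By \eqref{eqn:linear}, $\cN(L)\geq c(1+|v|^3)$, while $|\cS(L)|\leq C(1+|v|^3)$. Take $\sigma=\sigma_0e^{-\Lambda U}$ on this interval. For large $\Lambda$,
\[2L^3K_1=\sigma^2\left(\cS(L)+\Lambda\,\cN(L)\right)\geq c(1+|v|^3).\]
For $U\geq U_0$, take $h=U^{-9/4}$ and $\sigma=A\sqrt U$. The same lower bound holds on $[U_0,2U_0]$ by Lemma \ref{lem:model}.

The functions $U(r)$ and $h(r)$ now have a corner. The expression \eqref{eqn:K1} is affine in $(U_{rr},h_{rr})$, and the corner contributes a Dirac mass whose coefficient is the drop in $\sigma\cN(L)$ across it. If $A/\sigma_0$ is small, this coefficient is at least $c(1+|v|^3)$. Smooth the corner by convolution with a narrow bump function. Where the bump function is large, this term dominates. Elsewhere, the remaining terms are close to their values on one side of the corner. So the lower bound persists.

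Stretching the $r$--axis scales $\sigma_0$ and $A$ by the same small factor and preserves the sign of $K_1$. In this way we arrange $U_{rr}>-1$. For $\kappa>0$, we correct $h$ by a function that tends smoothly to zero, so that $h=M/2$ still holds on $[U_1,2U_1]$. By Remark \ref{rem:limit} and Lemma \ref{lem:weighted}, the curvature is positive for small $\kappa$. We remain free to take $\Lambda$ large and then $\sigma_0$ small.

\smallskip
\emph{Step 2: Shrinking the fibers.}
Use the coordinate $\rho=U-U_1\in(0,U_1]$. The cospheres are $q=\pm X(\rho)\gamma(\rho,p)$, where
\[X=\frac M{2\sigma},\quad\gamma=\frac2M\int_0^{|v|}f(U-\zeta^2/2)\,d\zeta,\quad\gamma_p=-\frac2{M|v|},\quad\gamma_{pp}=-\frac2{Mf|v|^3}.\]
Note that $\gamma(\rho,0)=1$ and $X_\rho/X\geq\Lambda$, and that $X$ is large if $\sigma_0$ is small. Fix a smooth non-increasing function $\psi(\rho)$ equal to $\rho^{-2}$ near $0$ and to $0$ near $U_1$. Replace the cospheres by
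\[q^2=X^2D,\qquad D=\gamma^2-\psi p^2.\]
Set $a=\gamma-p\gamma_p$, $b=-\gamma_p/a$, and $\beta=-\gamma_{pp}/a$. Differentiating $\ph=-X\sqrt D$ gives
\begin{equation}\label{eqn:cheeger}
\mu=\frac{X\gamma a}{\sqrt D},\qquad J^{-2}=\frac{\psi a}{\gamma D}+\beta,\qquad w=\frac{\psi p}{\gamma a}+b.
\end{equation}
In particular, the new cospheres are strongly convex, and $J$ and $w$ do not depend on $X$.

At fixed $p$, the function $\beta^{-1}=fv^2L$ has $\rho$--derivative $f\,\cN(L)>0$. The function
\[-\gamma/\gamma_p=v^2\int_0^1f\left(E+\tfrac12v^2(1-\zeta^2)\right)d\zeta\]
is also increasing in $\rho$. Hence $\gamma$ and $D$ increase, $a/\gamma$ decreases, and $J_\rho>0$.

Fix $\rho_0>0$ and $p_0>0$, and consider the compact set of unit covectors of the model with $\rho\geq\rho_0$ and $p\geq p_0$. By \eqref{eqn:K}, $K_1$ is a positive multiple of $\bar K_1+\Lambda\dot\rho\dot J/J$, where $\bar K_1$ and the dots refer to the metric with $\sigma=1$. The function $\dot\rho\dot J/J$ is continuous and positive. Indeed, at a turning point, $J$ is a smooth positive multiple of $|\dot\rho|$, and $\ddot\rho>0$ because $D_\rho>0$. So $K_1>0$ on this set for large $\Lambda$, and then $K_2=w^2+O(\sigma_0^2)>0$ for small $\sigma_0$. Both inequalities persist for small $\kappa$.

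\smallskip
\emph{Step 3: Small $p$.}
Two sets remain. One is $\rho\leq\rho_0$, where $\psi=\rho^{-2}$ and $p\leq\rho$. The other is $\rho\geq\rho_0$ and $p\leq p_0$. We choose $\rho_0$ small, and then $p_0$ so small that $D\geq\frac12$ on the second set. For small $p$, the formulas for $\gamma_p$ and $\gamma_{pp}$, together with \eqref{eqn:fbounds}, give the following. The constants are independent of $\kappa$, $R$, $\Lambda$, and $\sigma_0$.
\begin{itemize}
\item $\gamma-1$, $a-1$, and their first two $\rho$--derivatives are $O(pb)$.
\item The first two $\rho$--derivatives of $\log b$ and $\log\beta$ are bounded, and the first derivatives are at most $-c$.
\item $cp\leq b\leq C$ and $c\leq\beta\leq Cb/p$.
\end{itemize}
Let $I=J_\rho\sqrt D/(\gamma a)$, so that $|\dot J|=I/X$. We claim that on both sets
\begin{equation}\label{eqn:claims}
I>0,\qquad I_\rho\leq CI,\qquad0<Y_\rho\leq CY/\rho,\qquad Y_{\rho\rho}\leq CY_\rho.
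\end{equation}
On the second set, \eqref{eqn:cheeger} and the bounds above show that $\log J$ and $\log Y$ have bounded first and second derivatives, and first derivatives at least $c$. This gives \eqref{eqn:claims}.

On the first set, $Y=(Y_1^{-2}+Y_2^{-2})^{-1/2}$ with $Y_1=\rho(\gamma a/p)^{1/2}$ and $Y_2=b^{-1/2}$. Each $Y_i$ satisfies the last two inequalities in \eqref{eqn:claims}. So does $Y$, since it is a concave, increasing, homogeneous function of $(Y_1,Y_2)$. For $I$, put $\Delta=\rho^2D=\rho^2\gamma^2-p^2$. Then
\begin{gather*}
I=\frac{n_1+n_2}{\gamma a\,d^{3/2}},\qquad d=\frac a\gamma+\Delta\beta,\\
n_1=\frac{(a/\gamma)\Delta_\rho-(a/\gamma)_\rho\Delta}{2\rho},\qquad n_2=\frac{-\beta_\rho\Delta^2}{2\rho}.
\end{gather*}
Here $n_1=1+O(\rho)$ has bounded derivative, and $0\leq n_2\leq C\rho\Delta\beta$. Hence $I>0$, and the ratio $m=n_2/(n_1+n_2)$ is at most $\Delta\beta/d$ if $\rho_0$ is small. Since $\Delta_\rho>0$,
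\[\frac{I_\rho}I\leq C+m\left(\frac{2\Delta_\rho}\Delta-\frac1\rho\right)-\frac32\cdot\frac{\Delta\beta}d\cdot\frac{\Delta_\rho}\Delta\leq C+\frac{mD_\rho}{2D}.\]
The last term is bounded, because $m\leq C\rho^3D^2\beta$, $D_\rho=2p^2\rho^{-3}+O(p)$, and $p\beta\leq C$. This proves \eqref{eqn:claims}.

Now let $G=D/(\gamma a)^2$, so that $\dot\rho^2=G/X^2$. We have
\[X^2K_1=\frac{I\sqrt G}J\left(\frac{X_\rho}X-\frac{I_\rho}I\right),\qquad X^2\ddot Y=G\left(Y_{\rho\rho}-\frac{X_\rho}XY_\rho\right)+\tfrac12G_\rho Y_\rho.\]
The factor $\sqrt G/J$ has a positive limit at the turning points. So $K_1>0$ for large $\Lambda$. On both sets, $G_\rho\leq Cpw/\rho$ and $p/\rho^2\leq Cw$. Hence $\ddot Y/Y\leq Cw^2/X^2$, and $K_2>0$ for $p>0$ if $\sigma_0$ is small. This fixes $\Lambda$, $\sigma_0$, and $A$.

\smallskip
\emph{Step 4: Smoothing the center.}
Now fix $\kappa$ and $R$. By \eqref{eqn:radial}, $\gamma$ is a smooth function of $(\rho,p^2)$ near $(0,0)$. Replace $\gamma(\rho,p)$ by $\gamma(\zeta(\rho),p)$, where $\zeta$ is constant on $[0,\ep]$, $\zeta=\rho$ for $\rho\geq2\ep$, $|\zeta_\rho|\leq1$, and $|\zeta_{\rho\rho}|\leq C/\ep$. For $\rho\leq2\ep$, we have $p\leq2\ep$. The formulas above show that $I$ and $\sqrt p\,Y_\rho$ tend to $1$ there as $\ep\to0$, while their $\rho$--derivatives tend to $0$. So the estimates of Step 3 persist for small $\ep$.

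On $[0,\ep]$, replace $X$ by a function that has $X_\rho>0$ for $\rho>0$, is unchanged near $\ep$, and equals $1+\rho^2$ near $0$. On this interval $\gamma$ is independent of $\rho$. Thus $I=d^{-3/2}$ is decreasing, and $K_1>0$. Moreover $Y$ is concave in $\rho$, $Y_\rho\leq Y/\rho$, and $G_\rho=2\rho(w-b)^2$. As $X\geq1$, we get $K_2\geq w^2-(w-b)^2>0$ for $p>0$.

Near the center, the unit covectors are those whose norm in the smooth Riemannian metric $X^2d\rho^2+\rho^2g$ equals $\gamma(p)$. The function $p^2$ is smooth on $T^*D^n$ and vanishes over the center, so this defines a smooth Finsler metric. Along a radial geodesic, $J=\rho(1+\beta\rho^2)^{-1/2}$ and $t=\rho+\rho^3/3$. The curvature at the center is therefore $2+3\beta>0$.
\end{proof}

\section{The second disc and twisted spheres}\label{sec:disc2}

The large end of the neck has slope $A'R^{3/8}$, where we have no control over $A'$. Proposition \ref{pro:profile} allows us to close any end whose slope is small compared to $\sqrt R$.

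\begin{proposition}\label{pro:disc2}
Fix a small $\kappa$ and any $A'>0$. For large $R$, consider the mechanical metric with $h=U^{-9/4}$ and slope $A'U^{3/8}$ from Proposition \ref{pro:neck}. After a change near $U=R+a_\kappa$, it extends with positive flag curvature and $\Or(n)$ symmetry over a disc attached at that level.
\end{proposition}

\begin{proof}
Translate $U$ and $E$ so that the given level is $U=R$ and $a_\kappa$ becomes zero. Constants in this proof may depend on $\kappa$, but not on $R$.

Let $\hat M$ be the function $M$ of the profile $c_\kappa\hat f$. It is defined for $U<0$ and has positive derivative. Since $c_\kappa$ is small, there is a smooth function $\hat h$ on $[-3,2]$ with
\[\hat h_U>0,\qquad\hat h=\hat M/2\text{ on }[-3,-2],\qquad\hat h_U<\hat M_U\text{ on }[-3,0),\qquad\hat h(1)=1.\]
Let $L$ be defined by $f_{\kappa,R}$ and $h=R^{-9/4}\hat h(U/R)$, for $-3R\leq U\leq2R$. Let $L_0$ be defined by $f_\kappa$, so that $\cS(L_0)\geq0$. Set
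\[\la=L_0'/L_0,\quad\bU=1+|U|,\quad m=\max(|v|,\bU^{1/2}),\quad b=\max(|v|,\sqrt R).\]

We need three estimates. First, $L-L_0$ is $R^{-7/4}$ times a fixed smooth function of $(U/R,v/\sqrt R)$. Its behavior for large $|v|$ is given by \eqref{eqn:split}, so
\begin{equation}\label{eqn:err}
|(L-L_0)^{(i)}|\leq CR^{-9/4}\,b\,(b/R)^i,\qquad i\leq2.
\end{equation}

Second, $0<\la\leq C/m$ if $v\leq\bU^{1/2}$, and $0<\la\leq Cv/\bU$ otherwise. For $v\leq-\bU^{1/2}$, this follows from \eqref{eqn:moments}. For $|v|\leq\bU^{1/2}$, it follows by rescaling, since $f_\kappa$ is a power at both ends. For larger $v$, we have $\la\leq1/v+vM_U/M$, and $M_U/M\leq C/\bU$ for the profile $f_\kappa$.

Third, $h^-_U\geq cR^{-13/4}$ and $h^+_U\geq c\bU^{-13/4}$. For $U\leq-\delta R$, the bound on $h^+_U$ holds by scaling. For $U\geq-\delta R$, with $\delta$ small and $R$ large, it holds because $M_U\geq c\bU^{-13/4}$ for $U\leq0$ and $M_U\geq c$ for $U\geq0$, while $h_U\leq CR^{-13/4}$. In particular, $0<h<M$. The interval $[-4m^2,-3m^2]$ contributes at least $cm^{-7/2}$ to the integral for $\cN(L_-)$, so
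\[\cN(L)\geq c\left(m^{-7/2}+|v|^3h^\pm_U\right).\]

The last two estimates imply
\begin{equation}\label{eqn:Nbound}
R^{-5/4}\,b\left(\la^2+b^2/R^2\right)\leq C\,\cN(L).
\end{equation}
Indeed, if $v\geq\bU^{1/2}$, the term involving $\la$ is at most $Cv^3\bU^{-13/4}$. In all other cases, each term on the left is at most $Cm^{-7/2}$ if $|v|\leq\sqrt R$, and at most $C|v|^3R^{-13/4}$ if $|v|\geq\sqrt R$.

Since $L_s^2/L\geq2U_r\la L_s-U_r^2\la^2L$, Equation \eqref{eqn:K1} gives
\begin{equation}\label{eqn:lin}
2L^3K_1\geq3U_r\la L_s-\tfrac32U_r^2\la^2L-L_{ss}-2U_{rr}L.
\end{equation}
The right side is linear in $L$, and it equals $U_r^2(3\la L'-\frac32\la^2L-L'')-U_{rr}\cN(L)$. For $L_0$, the expression in parentheses is $\cS(L_0)\geq0$. By \eqref{eqn:err} and \eqref{eqn:Nbound}, the right side of \eqref{eqn:lin} is therefore at least
\[\left(-C_1U_r^2/R-U_{rr}\right)\cN(L)\]
for some constant $C_1>0$.

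Define $U(r)$ for $r\geq0$ by
\[U_{rr}=-\ep-C_1U_r^2/R,\qquad U(0)=R,\]
with $U_r(0)$ equal to the given slope, which is $o(\sqrt R)$. The function $U$ rises to a maximum $U_*=R+o(R)$ and then decreases. We stop at $U=-3R$. Along the way,
\[U_r^2=\frac{\ep R}{C_1}\left(e^{2C_1(U_*-U)/R}-1\right).\]
So we can fix $\ep>0$, independent of $R$, such that $U_r^2<R$ and $U_{rr}>-1$. The right side of \eqref{eqn:lin} is then at least $\ep\,\cN(L)$, and the flag curvature is positive by Lemma \ref{lem:weighted}.

Next we attach this piece to the neck. The values of $U$ and $U_r$ match at $r=0$. Those of $h$ and $h_r$ differ by $o(R^{-9/4})$ and $o(R^{-11/4})$, respectively. Correct this by adding $R^{-9/4}\chi_R(r/\sqrt R)$ to $h$, where $\chi_R$ is supported in $[0,1]$ and tends to zero in $C^2$. This changes the $i$--th $s$--derivative of $L$ by $o(1)R^{-9/4}b\,(b/\sqrt R)^i$. By \eqref{eqn:Nbound}, the right side of \eqref{eqn:lin} changes by $o(1)\cN(L)$, so it stays positive. Now $U$ and $h$ are $C^1$ across $r=0$. The conditions $K_1>0$ and $U_{rr}>-1$ hold on both sides, and they are open and convex in $(U_{rr},h_{rr})$. They therefore survive smoothing.

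Finally, for $U\leq-2R$, we have $h=M/2$, and only the part of the profile proportional to $|E|^{-3/2}$ is involved. There, \eqref{eqn:radial} holds in all directions, and $F$ is a constant multiple of the norm of the Riemannian metric
\[(2|U|)^{-2}dr^2+(2|U|)^{-1}g.\]
Its warping function is decreasing and strictly concave in arc length, with slope $U_r/\sqrt{2|U|}\in(-1,0)$. Continue it as a strictly concave function that ends like the warping function of a round sphere. This closes the disc with positive sectional curvature.
\end{proof}

We can now prove the main result, in a form that also keeps track of symmetry.

\begin{theorem}\label{thm:twisted}
Let $n\geq3$, and let $\Phi$ be a diffeomorphism of $\s^{n-1}$. The twisted sphere $D^n\cup_\Phi D^n$ admits a Finsler metric of positive flag curvature. If $\Phi$ commutes with a subgroup of $\Or(n)$, the metric can be chosen invariant under that subgroup.
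\end{theorem}

A homotopy sphere of dimension $n\geq6$ is a twisted sphere by Smale \cite{Smale}, and one of dimension five is standard by \cite{KM,Smale}. So this theorem implies Theorem \ref{thm:A}, and with it Theorem \ref{thm:B}.

\begin{proof}
Let $g(0)$ be the unit round metric, and let $g(1)=\Phi^*g(0)$. Fix $U_0$, and take $A$ from Proposition \ref{pro:disc1}. Proposition \ref{pro:neck} then provides $A'$. Choose $\kappa$ small enough for Propositions \ref{pro:neck}, \ref{pro:disc1}, and \ref{pro:disc2}, and then choose $R$ large.

The first disc agrees with the neck near $U=2U_0$. On $[R/2,2R]$, the map $\mathrm{id}\times\Phi$ identifies the neck with the mechanical metric over the standard round sphere, and Proposition \ref{pro:disc2} closes it by a second disc. The resulting manifold is $D^n\cup_\Phi D^n$, and its flag curvature is positive everywhere. The only ingredient that is not $\Or(n)$--invariant is the path of convex combinations of $g(0)$ and $g(1)$, which proves the last statement.
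\end{proof}

\section{Future directions}\label{sec:future}

Our metrics are very far from reversible. In the neck, the two radial directions have lengths in the ratio $h^+/h^-$, which grows like $U^{19/4}$. This asymmetry is what allows the weight $y$ to be convex as a geodesic passes its turning point. For a reversible metric of the same type, $y$ has a maximum there.

\begin{question}
Does a Hitchin sphere admit a reversible Finsler metric of positive flag curvature?
\end{question}

The construction also gives no control on pinching. Rademacher's sphere theorem \cite{Rademacher} determines the homotopy type of a simply connected, suitably pinched Finsler manifold, and it would be interesting to know whether its hypothesis also restricts the smooth structure.

Finally, the curvature of $N$ plays no role in the proof of Proposition \ref{pro:neck} once $\sigma/\sqrt U$ is large. The neck might therefore be used with ends other than discs. A first test is the following.

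\begin{question}
Let $\Sigma$ be a homotopy sphere, and let $Q$ be a projective space of the same dimension. Does $Q\,\#\,\Sigma$ admit a Finsler metric of positive flag curvature?
\end{question}

\end{document}
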